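\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cHNA}{\mathcal{H}^{\mathrm{NA}}}
\newcommand{\Xdiv}{X^{\mathrm{div}}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\g}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
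\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}

\begin{document}

\title[The Ding functional beyond the stability threshold]{The topology of the Ding functional beyond the stability threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the topology of the low sublevel sets of the twisted Ding functional on a polarized manifold of any dimension, for every parameter outside a closed countable set of algebro-geometric thresholds. The answer is a compact semialgebraic space of barycenters, defined by test configurations and valuations. This extends the description due to Djadli and Malchiodi for the mean field equation on Riemann surfaces. We also show that solutions can blow up at finite levels of the functional only at these thresholds. The proofs rest on writing the functional as a minimum of geodesically convex ones.
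\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
Let $X$ be a complex projective manifold of dimension $n\ge1$, and $L$ an ample line bundle of volume $V=(L^n)$. Given $\g>0$ and a smooth form $\theta\in c_1(X)-\g c_1(L)$, a problem going back to Aubin~\cite{Aub} asks for a K\"ahler form in $c_1(L)$ whose Ricci form is $\g$ times itself plus $\theta$. Fix a K\"ahler form $\om\in c_1(L)$, and let $\mu$ be the volume form of mass one with $\Ric(\mu)=\g\om+\theta$. In terms of a potential $u$, the equation $\Ric(\om_u)=\g\om_u+\theta$ reads
\begin{equation}\tag{$\mathrm{MA}_\g$}\label{equ:MA}
\MA(u)=\mu_{\g,u}:=\frac{e^{-2\g u}\mu}{\int_Xe^{-2\g u}\mu}.
\end{equation}
Its solutions are the critical points of the Ding functional
$$
D_\g(u):=-\frac1{2\g}\log\int_Xe^{-2\g u}\mu-E(u),
$$
defined on the space $\cE^1$ of potentials whose Monge--Amp\`ere energy $E$ is finite.

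When $\g$ is smaller than the stability threshold $\delta(X,L)$ of~\cite{FO,BlJ}, the functional $D_\g$ is coercive and has a minimizer. This was proved in~\cite{BBJ} for $\theta\ge0$, and by K.~Zhang~\cite{Zha} in general. For $\g>\delta(X,L)$ the functional is unbounded below. Any variational treatment of~\eqref{equ:MA} must then start from the topology of the sets $\{D_\g<a\}$ with $a\ll0$.

In dimension one this topology is known. Here~\eqref{equ:MA} is the mean field equation with parameter $\rho=4\pi\g V$, and solutions can blow up only when $\rho$ is a multiple of $8\pi$~\cite{BM,LS}. For $8\pi k<\rho<8\pi(k+1)$, the low sublevel sets have the homotopy type of the space of \emph{formal barycenters}, that is, of probability measures with at most $k$ points in their support. This was proved by Malchiodi~\cite{Mal}, building on~\cite{DM,Dja}. Since this space is not contractible, the equation has a solution. The latter is Djadli's theorem~\cite{Dja}, which followed the earlier results~\cite{StT,DJLW,CL}.

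These arguments use the fact that concentration takes place at finitely many points, each at the same cost. When $n\ge2$, concentration can take place along subvarieties, and its cost depends on their global position. We know of no earlier description of the low sublevel sets in that case, and the purpose of this paper is to give one.

\subsection*{Main results}
Following~\cite{BHJ1}, we view an ample test configuration for $(X,L)$ as a function $\f$ on the set $\Xdiv$ of divisorial valuations, and write $\cHNA$ for the set of these functions. Denote by $E(\f)$ the non-Archimedean energy of $\f$, by $A(v)$ the log discrepancy of $v\in\Xdiv$, and by $c(v)\subset X$ its closed center. The \emph{locus destabilized by $\f$} at the parameter $\g$ is
$$
Z_\g(\f):=\bigcup\left\{c(v)\mid v\in\Xdiv,\ \g^{-1}A(v)+\f(v)<E(\f)\right\}.
$$
It is a proper Zariski closed subset of $X$, and increases with $\g$. We define the \emph{threshold} of a subset $Z\subset X$ as
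$$
\delta(Z):=\inf\left\{\g>0\mid Z\subset Z_\g(\f)\text{ for some }\f\in\cHNA\right\}\in[0,+\infty].
$$
The important point is that a single test configuration must destabilize all the points of $Z$. Let $\Gamma\subset\R$ be the closure of the set of finite values of $\delta$ on nonempty finite sets.

Next, embed $X$ in a projective space by a sufficiently ample line bundle (see \S\ref{sec:moment}). Identifying a line with the orthogonal projection onto it, we get an embedding $\iota$ of $X$ in a space of Hermitian matrices. Set
$$
\cC:=\conv\iota(X)\quad\text{and}\quad\Sigma_\g:=\bigcup_{\delta(Z)\le\g}\conv\iota(Z)\subset\cC.
$$
Each probability measure $\nu$ on $X$ has a \emph{moment matrix} $B(\nu):=\int_X\iota\,d\nu\in\cC$.

\begin{thmA}
The set $\Gamma$ is well-ordered, hence countable, with smallest element $\delta(X,L)$. For each $\g>0$ outside $\Gamma$, the following hold.
\begin{itemize}
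\item[(i)] The set $\Sigma_\g$ is compact and semialgebraic, and its homotopy type depends only on $(X,L,\g)$.
\item[(ii)] For each $a\in\R$, the map $u\mapsto B(\mu_{\g,u})$ is a homotopy equivalence from $\{D_\g<a\}$ to an open neighborhood $O_a$ of $\Sigma_\g$ in $\cC$. As $a\to-\infty$, the $O_a$ decrease and form a basis of neighborhoods of $\Sigma_\g$. In particular,
$$
\varinjlim_{a\to-\infty}H^*\left(\{D_\g<a\}\right)\simeq H^*(\Sigma_\g).
$$
\item[(iii)] If $\{D_\g<a\}$ contains no solution of~\eqref{equ:MA}, then it is homotopy equivalent to $\Sigma_\g$.
\end{itemize}
\end{thmA}

On a curve we have $\delta(Z)=2|Z|/V$, and $\Sigma_\g$ is a space of formal barycenters; see Example~\ref{exam:curve}. In general, the thresholds $\delta(Z)$ also play the role of the multiples of $8\pi$ in the analysis of blow-up.

\begin{thmB}
Let $\g_j\to\g>0$, and let $u_j$ solve $(\mathrm{MA}_{\g_j})$, with $\sup u_j=0$ and $\inf u_j\to-\infty$. Suppose that $\MA(u_j)$ converges weakly to $\nu$. Then $\delta(\supp\nu)\le\g$, so that $\nu$ is carried by a proper Zariski closed subset. If $D_{\g_j}(u_j)$ is bounded below, then
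$$
\delta(\supp\nu)=\g\quad\text{and}\quad\g\in\Gamma.
$$
\end{thmB}

The argument for Theorem A~(iii) also applies with $a=+\infty$, which gives the following consequence. Here the empty set counts as non-contractible.

\begin{corC}
If $\g\notin\Gamma$ and $\Sigma_\g$ is not contractible, then~\eqref{equ:MA} has a smooth solution for every $\mu$. When $X$ is an abelian variety, this applies to every $\g>0$ outside $\Gamma$.
\end{corC}

One part of the one-dimensional theory is not extended here. For $n\ge2$ and $\g\notin\Gamma$, we do not know whether there can be solutions $u_j$ with $D_\g(u_j)\to-\infty$. This is why (iii) carries a hypothesis, and why we obtain no analogue of the degree formula of Chen and Lin~\cite{CL}. Parts (i) and (ii) and Corollary C do not depend on this question.

\subsection*{Convex majorants and destabilizing rays}
The functional $D_\g$ is in general not geodesically convex. We show that it can nevertheless be written as
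$$
D_\g(u)=\min_{B\in\cC}G_\g(B,u),
$$
where $G_\g(B,\cdot)$ is convex along geodesics, by Berndtsson's theorem~\cite{Bern}, and $G_\g(\cdot,u)$ has convex sublevel sets. Minimizing over $u$ instead gives a function $F_\g$ on $\cC$. The two convexity properties imply that $\{D_\g<a\}$ and $\{F_\g<a\}$ are homotopy equivalent, in the manner of Dowker's theorem on relations~\cite{Dow}.

It remains to understand where $F_\g$ tends to $-\infty$. If this happens along a sequence $B_j\to B$, convexity produces a psh ray along which a Bergman kernel decays exponentially, at each point of the support of any measure with moment matrix $B$. The multiplier ideals of the ray then give one test configuration that destabilizes all these points. It can be taken in a bounded family, and the countability of $\Gamma$ follows by Noetherianity.

\subsection*{Relation to earlier work}
The approximation of a psh ray by test configurations through multiplier ideals, with control of the energy, is due to Berman, Boucksom and Jonsson~\cite{BBJ}; what we need is stated in Theorem~\ref{thm:BBJ}. Weak limits of geodesic segments and the Legendre transform of Ross and Witt Nystr\"om~\cite{RWN} were applied to the Ding functional by Darvas and K.~Zhang~\cite{DZ}. Our use of H\"older's inequality in \S\ref{sec:ray} follows Demailly and Koll\'ar~\cite{DK}. The Gram matrices below are those of the theory of balanced metrics~\cite{Don}, although we use a single line bundle and take no semiclassical limit. The descent map is the Ricci iteration of~\cite{Rub,BBEGZ}, and~\eqref{equ:MA} was studied as a mean field equation in~\cite{Berm}.

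\subsection*{Organization of the paper}
\begin{itemize}
\item Section~\ref{sec:prelim} collects the facts we need from pluripotential theory.
\item Section~\ref{sec:red} reduces the Ding functional to a function on $\cC$.
\item Section~\ref{sec:val} studies the loci destabilized by test configurations.
\item Section~\ref{sec:crit} relates the convex majorants to the thresholds $\delta(Z)$.
\item Section~\ref{sec:blow} describes $\Gamma$ and $\Sigma_\g$, and proves Theorem B.
\item Section~\ref{sec:top} proves Theorem A and Corollary C, and gives examples.
\end{itemize}

\section{Finite energy potentials and the Ricci iteration}\label{sec:prelim}
This section recalls known results. We normalize $dd^c$ by $dd^c\log|z|=\delta_0$, and fix a Hermitian metric on $L$ with curvature $\om$. We write $\om_u=\om+dd^cu$ and $\MA(u)=V^{-1}\om_u^n$.

\subsection{Finite energy potentials}
Our references are~\cite{BBGZ,BBEGZ}. The energy $E$ is defined on $\om$-psh functions, with $E(0)=0$ and $E(u+c)=E(u)+c$. It is increasing, concave, and usc in the weak (that is, $L^1$) topology. On $\cE^1=\{E>-\infty\}$ it satisfies
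\begin{equation}\label{equ:conc}
E(w)-E(u)\le\int_X(w-u)\MA(u).
\end{equation}
We give $\cE^1$ the strong topology, in which $u_j\to u$ means that $u_j\to u$ weakly and $E(u_j)\to E(u)$. Set
$$
\cE^1_{\sup}:=\{u\in\cE^1\mid\sup u=0\},\qquad\cE^1_C:=\{u\in\cE^1_{\sup}\mid E(u)\ge-C\}.
$$
The set $\cE^1_C$ is weakly compact, and its elements have zero Lelong numbers. By the uniform Skoda theorem~\cite{Zer}, $e^{-u}$ is therefore bounded in each $L^q$ as $u$ ranges over $\cE^1_C$. This has the following standard consequence.

\begin{lem}\label{lem:skoda}
Suppose that $\g_j\to\g>0$ and $u_j\to u$ weakly, with $\sup u_j$ and $E(u_j)$ bounded. Then $e^{-2\g_ju_j}\to e^{-2\g u}$ in $L^q$ for all $q<\infty$. In particular, $D_\g$ is continuous on $\cE^1$. On $\cE^1_C$ it is weakly lsc, and bounded locally uniformly in $\g$.
\end{lem}

We also use the solution of the Calabi--Yau equation in the following form.

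\begin{thm}[\cite{Kol98,Kol03,BBGZ}]\label{thm:CY}
Let $\nu=f\mu$ be a probability measure with $f\in L^2$. There is a unique $w\in\cE^1_{\sup}$ with $\MA(w)=\nu$. It is continuous and bounded in terms of $\|f\|_{L^2}$, and the map $f\mapsto w$ is continuous from $L^2$ to $C^0$. The maximizers of $u\mapsto E(u)-\int u\,d\nu$ on $\cE^1$ are the functions $w+c$ with $c\in\R$.
\end{thm}

A solution of~\eqref{equ:MA} in $\cE^1$ is thus continuous. By~\cite{SzT}, it is then smooth, with $\om_u>0$.

\subsection{Psh paths and geodesics}
A \emph{psh path} is a family $(U_t)$ of $\om$-psh functions, indexed by an open interval, such that $U(x,\tau):=U_{-\log|\tau|}(x)$ is psh with respect to the pullback of $\om$. It is a \emph{psh ray} if the interval is $(0,\infty)$. For each $x$, the function $t\mapsto U_t(x)$ is convex. If one $U_t$ lies in $\cE^1$, then all do, and $t\mapsto U_t$ is continuous~\cite[Proposition 1.5]{BBJ}.

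Any $u,w\in\cE^1$ are joined by a \emph{psh geodesic} $[u,w]_t$, $t\in[0,1]$, the largest psh path whose boundary values are at most $u$ and $w$~\cite{Dar}. We need the following properties.
\begin{itemize}
\item The energy $E([u,w]_t)$ is affine in $t$~\cite[Theorem 1.7]{BBJ}.
\item The map $(u,w,t)\mapsto[u,w]_t$ is continuous. Indeed, geodesics have constant speed for the Darvas metric, and are stable under convergence of their endpoints~\cite[Proposition 1.11]{BDL}.
\item If $\sup w=0$, then $\sup\,[0,w]_t=0$ for all $t$~\cite[Proposition 1.10]{BBJ}.
\item If $u,w$ are bounded, then $|[u,w]_t-u|\le t\sup|w-u|$, by convexity and maximality.
\end{itemize}

\subsection{The Ricci iteration}
Fix $\g>0$. For $u\in\cE^1$, define $R(u)\in\cE^1_{\sup}$ by $\MA(R(u))=\mu_{\g,u}$. The map $R\colon\cE^1\to C^0(X)$ is continuous.

\begin{lem}\label{lem:ricci}
The map $R$ has the following properties.
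\begin{itemize}
\item[(i)] For $s\in[0,1]$ we have $D_\g((1-s)u+sR(u))\le D_\g(u)$. If $D_\g(R(u))=D_\g(u)$, then $u$ solves~\eqref{equ:MA}.
\item[(ii)] If $\cE^1_C\cap\{D_\g\le b\}$ contains no solution of~\eqref{equ:MA}, then there is $\kappa>0$ such that $D_\g\circ R\le D_\g-\kappa$ on this set.
\end{itemize}
\end{lem}
\begin{proof}
Set $w=R(u)$ and $u_s=(1-s)u+sw$. Jensen's inequality and the concavity of $E$ give
$$
D_\g(u_s)-D_\g(u)\le\int(u_s-u)\mu_{\g,u}-E(u_s)+E(u)\le-s\left(E(w)-E(u)-\int(w-u)\mu_{\g,u}\right).
$$
By Theorem~\ref{thm:CY}, the last bracket is nonnegative, and vanishes only if $u-w$ is constant. This proves (i).

If (ii) fails, the set contains a sequence with $D_\g(u_j)-D_\g(R(u_j))\to0$, which we may assume converges weakly to $u\in\cE^1_C$. By Lemma~\ref{lem:skoda} and Theorem~\ref{thm:CY}, $R(u_j)\to R(u)$ uniformly. Hence $D_\g(u)\le\lim D_\g(u_j)=D_\g(R(u))$. Thus $D_\g(u)\le b$, and $u$ is a solution by (i), a contradiction.
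\end{proof}

\section{A finite-dimensional reduction}\label{sec:red}
In this section we construct the functionals $G_\g$ and $F_\g$. From now on we fix an arbitrarily large number $\bar\g$, and all parameters lie in $(0,\bar\g)$.

\subsection{Moment matrices}\label{sec:moment}
Let $M_0$ be a very ample line bundle, with a Fubini--Study metric of curvature $\eta$. Give $M=pM_0$ the induced metric. We call $M$ \emph{admissible} if the map $\mathrm{Sym}^pH^0(X,M_0)\to H^0(X,M)$ is onto and
\begin{equation}\label{equ:adm}
(p-n-1)\eta+\Ric(\mu)\ge\bar\g\om.
\end{equation}
This holds for all large $p$, and is the meaning of `sufficiently ample' in the introduction. We fix such an $M$. An orthonormal basis $s_1,\dots,s_N$ of $H^0(X,M)$ for the quotient inner product then satisfies $\sum_i|s_i|^2=1$.

\begin{lem}\label{lem:gg}
If $\psi$ is $\om$-psh and $e^{-2\g\psi}$ is integrable near $x$, then there is $s\in H^0(X,M)$ with $s(x)\ne0$ and $\int_X|s|^2e^{-2\g\psi}\mu<\infty$.
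\end{lem}
\begin{proof}
By~\eqref{equ:adm} and Nadel vanishing, $H^i(X,(M-iM_0)\otimes\cJ(\g\psi))=0$ for $1\le i\le n$, where $\cJ$ denotes the multiplier ideal. By Castelnuovo--Mumford regularity, $M\otimes\cJ(\g\psi)$ is globally generated.
\end{proof}

Let $\xi(x)\in\C^N$ be the unit column vector $(s_i(x))_i$, computed in a unit frame of $M$ at $x$, and set $\iota(x):=\xi(x)\xi(x)^*$. The set $\cC=\conv\iota(X)$ is compact, and consists of the moment matrices $B(\nu)$ of all probability measures $\nu$. These matrices are positive semidefinite of trace one. By Carath\'eodory's theorem, $B(\nu)$ is a convex combination of at most $N^2$ points of $\iota(\supp\nu)$.

For $B\in\cC$, set
$$
Z_B:=\{x\in X\mid\xi(x)\in\operatorname{im}B\}.
$$
If $B=B(\nu)$, then $\operatorname{im}B$ is spanned by $\xi(\supp\nu)$. Thus $Z_B$ is the common zero set of the sections of $M$ that vanish on $\supp\nu$.

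\subsection{Convex majorants}
For $u\in\cE^1$, consider the positive definite matrix
$$
H_u:=\int_X\iota\,e^{-2\g u}\mu,
$$
whose dependence on $\g$ is left implicit. Its trace is $\int e^{-2\g u}\mu$, so that
$$
B_u:=H_u/\tr H_u=B(\mu_{\g,u}).
$$
The corresponding Bergman kernel is
$$
K_u(x):=\tr\left(H_u^{-1}\iota(x)\right)=\sup_{0\ne s\in H^0(X,M)}\frac{|s(x)|^2}{\int_X|s|^2e^{-2\g u}\mu}.
$$
For $B\in\cC$ and $u\in\cE^1$ we define
$$
G_\g(B,u):=\frac1{2\g}\log\tr\left(BH_u^{-1}B\right)-E(u).
$$
This is continuous in $(\g,B,u)$, and does not change when a constant is added to $u$.

Suppose that $B=B(\nu)$, and pick $x_1,\dots,x_r\in\supp\nu$ such that the $\xi(x_i)$ span $\operatorname{im}B$. There is $C>0$ such that $C^{-1}\iota(x)\le B^2\le C\sum_i\iota(x_i)$ for all $x\in Z_B$. For all $u$ we therefore have
\begin{equation}\label{equ:kernel}
C^{-1}\sup_{Z_B}K_u\le\tr\left(BH_u^{-1}B\right)\le C\sum_iK_u(x_i).
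\end{equation}

\begin{prop}\label{prop:G}
The functional $G_\g$ has the following properties.
\begin{itemize}
\item[(i)] We have $G_\g(B,u)\ge D_\g(u)$, with equality for $B=B_u$.
\item[(ii)] The function $B\mapsto\exp(2\g G_\g(B,u))$ is convex.
\item[(iii)] The function $u\mapsto G_\g(B,u)$ is convex along psh geodesics.
\item[(iv)] If $u$ solves~\eqref{equ:MA}, then it minimizes $G_\g(B_u,\cdot)$ on $\cE^1$.
\end{itemize}
\end{prop}
\begin{proof}
The Cauchy--Schwarz inequality gives $1=(\tr B)^2\le\tr(BH_u^{-1}B)\tr H_u$, with equality for $B=B_u$. This is (i). Part (ii) holds because $\tr(BH_u^{-1}B)$ is a positive quadratic form in $B$.

Let $U$ be a smooth psh path. The metric of $M$, the volume form $\mu$ and the weight $e^{-2\g U}$ define a metric on the pullback of $M-K_X$ to the product of $X$ with an annulus. Its curvature $p\eta+\Ric(\mu)+\g dd^cU$ is semipositive by~\eqref{equ:adm}. By~\cite{Bern}, the trivial bundle with fiber $H^0(X,M)$ and the resulting $L^2$ metric has semipositive curvature. Passing to the dual bundle, we see that $t\mapsto\log(\zeta^*H_{U_t}^{-1}\zeta)$ is convex for each nonzero $\zeta\in\C^N$.

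On a smaller interval, any psh path in $\cE^1$ is a decreasing limit of smooth ones~\cite{BK}, so the same conclusion holds for it by monotone convergence. A sum of log-convex functions is log-convex. Letting $\zeta$ run over the columns of $B$, we find that $\log\tr(BH_{U_t}^{-1}B)$ is convex. Since $E$ is affine along geodesics, (iii) follows.

Let $u$ be a solution, let $w$ be a bounded $\om$-psh function, and set $U_t=[u,w]_t$. As $U_t-u=O(t)$ uniformly on $X$, we have
$$
D_\g(U_t)-D_\g(u)=\int(U_t-u)\mu_{\g,u}-E(U_t)+E(u)+O(t^2).
$$
Since $\mu_{\g,u}=\MA(u)$, this is at least $-Ct^2$ by~\eqref{equ:conc}. By (i) we get $G_\g(B_u,U_t)\ge G_\g(B_u,u)-Ct^2$, and convexity then forces $G_\g(B_u,w)\ge G_\g(B_u,u)$. Bounded potentials are dense in $\cE^1$, which proves (iv).
\end{proof}

\subsection{Comparison of sublevel sets}
Define
$$
F_\g(B):=\inf_{u\in\cE^1}G_\g(B,u)\in[-\infty,+\infty)\quad\text{and}\quad O_a:=\{F_\g<a\}\subset\cC.
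$$
The function $F_\g$ is usc, so $O_a$ is open in $\cC$.

\begin{lem}\label{lem:select}
Let $O\subset\cC$ be open, and let $g\colon O\to\R$ be lsc with $F_\g<g$. Then there is a continuous map $\Phi\colon O\to\cE^1_{\sup}$ such that $G_\g(B,\Phi(B))<g(B)$ for all $B\in O$.
\end{lem}
\begin{proof}
The open sets $\{G_\g(\cdot,u)<g\}$ with $u\in\cE^1$ cover $O$. We can therefore find $u_k\in\cE^1$ and continuous functions $\chi_k\colon O\to[0,1]$, $k\ge1$, with the following properties: their supports form a locally finite family, $G_\g(\cdot,u_k)<g$ on $\supp\chi_k$, and the sets $\{\chi_k=1\}$ cover $O$. Set $\Phi_0=0$ and
$$
\Phi_k(B):=[\Phi_{k-1}(B),u_k]_{\chi_k(B)}.
$$
These maps are continuous, and the sequence is locally stationary. The inequality $G_\g(B,\Phi_k(B))<g(B)$ holds when $\chi_k(B)=1$, and persists for all larger $k$ by Proposition~\ref{prop:G}~(iii). We take for $\Phi$ the limit, normalized by subtracting its supremum.
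\end{proof}

\begin{thm}\label{thm:red}
For all $\g$ and all $a\in\R$, the map $u\mapsto B_u$ is a homotopy equivalence from $\{D_\g<a\}$ to $O_a$.
\end{thm}
\begin{proof}
The map takes values in $O_a$, since $F_\g(B_u)\le D_\g(u)$. Let $\Phi$ be given by Lemma~\ref{lem:select} for $O=O_a$ and $g=a$. It takes values in $\{D_\g<a\}$, by Proposition~\ref{prop:G}~(i).

For $B\in O_a$, the function $G_\g(\cdot,\Phi(B))$ is less than $a$ at $B$ and at $B_{\Phi(B)}$, hence on the segment between them. This segment thus lies in $O_a$. For $u\in\{D_\g<a\}$, the function $G_\g(B_u,\cdot)$ is less than $a$ at $u$ and at $\Phi(B_u)$, hence on the geodesic between them. This geodesic thus lies in $\{D_\g<a\}$. The segments and the geodesics are the two required homotopies.
\end{proof}

\section{Test configurations and destabilized loci}\label{sec:val}
We now turn to the algebraic side, using~\cite{BHJ1,BBJ} for background.

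\subsection{Non-Archimedean potentials}
The set $\Xdiv$ consists of the trivial valuation and the positive rational multiples of $\ord_F$, for $F$ a prime divisor over $X$. The set $\cHNA$ consists of the functions
\begin{equation}\label{equ:FS}
\f(v)=\max_j\left\{\la_j-m^{-1}v(\sigma_j)\right\},
\end{equation}
where $\la_j\in\Q$, and the $\sigma_j\in H^0(X,mL)$ are finitely many nonzero sections with no common zero. The energy $E(\f)$ is the self-intersection of the compactified test configuration, divided by $(n+1)V$. It is increasing in $\f$, and $E(\f)\le\sup\f=\max_j\la_j$.

Since the $\alpha$-invariant of $L$ is positive (see~\cite{BlJ}), there is $\alpha>0$ such that $\alpha v(\sigma)\le mA(v)$ for all $v$, all $m$, and all nonzero $\sigma\in H^0(X,mL)$. Hence
\begin{equation}\label{equ:alpha}
A(v)\ge\alpha\left(\sup\f-\f(v)\right).
\end{equation}

A \emph{flag ideal} is a $\C^*$-invariant ideal $\fa=\sum_i\tau^i\fa_i$ on $X\times\C$ containing a power of $\tau$. It defines the function $\f_\fa(v):=\max_i\{-v(\fa_i)-i\}$. If $kL\otimes\fa$ is globally generated, then $k^{-1}\f_\fa\in\cHNA$. We write $\cHNA_{k,\ell}$ for the set of these functions $k^{-1}\f_\fa$ with $\tau^{k\ell}\in\fa$.

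The following statement gathers~\cite[Lemmas 4.3, 5.3 and 5.6--5.8]{BBJ}. Its first part comes from~\cite{BHJ2}, and the uniformity of $m_0$ is explicit in the proof of~\cite[Lemma 5.6]{BBJ}.

\begin{thm}\label{thm:BBJ}
Psh rays and test configurations are related as follows.
\begin{itemize}
\item[(i)] For $\f$ as in~\eqref{equ:FS}, the psh ray $U_t=\max_j\{m^{-1}\log|\sigma_j|+\la_jt\}$ satisfies $E(U_t)=tE(\f)+O(1)$.
\item[(ii)] There is an integer $m_0$, depending only on $(X,L)$, with the following property. Let $U$ be a psh ray in $\cE^1_{\sup}$, extended across $\tau=0$ as a quasi-psh function. For each $m\ge1$, the multiplier ideal $\fa_m=\cJ(mU)$ defines a flag ideal, and $(m+m_0)L\otimes\fa_m$ is globally generated. The function $\f_m=(m+m_0)^{-1}\f_{\fa_m}$ satisfies
$$
\sup\f_m=0\quad\text{and}\quad E(\f_m)\ge\lim_{t\to\infty}t^{-1}E(U_t).
$$
\end{itemize}
\end{thm}

\subsection{Destabilized loci in families}
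Each $v\in\Xdiv$ has a unique $\C^*$-invariant extension $w$ to $X\times\C$ with $w(\tau)=1$. Its center is $c(v)\times\{0\}$, and $A_{X\times\C}(w)=A(v)+1$. For a flag ideal $\fa$ and real numbers $a\ge0$ and $b$, the log discrepancy of $w$ with respect to $\fa^a\tau^b$ is therefore
\begin{equation}\label{equ:discr}
A_{X\times\C}(w)-aw(\fa)-bw(\tau)=A(v)+a\f_\fa(v)+1-b.
\end{equation}
Take an equivariant log resolution of $\tau\fa$ that is an isomorphism over $\C^*$. Up to scaling, each component of its central fiber defines a valuation $w$ of this form.

\begin{lem}\label{lem:constr}
For each $\f\in\cHNA$, the set $Z_\g(\f)$ is Zariski closed and different from $X$. For all $k,\ell,q\ge1$, the set
$$
\left\{(x_1,\dots,x_q)\in X^q\mid\{x_1,\dots,x_q\}\subset Z_\g(\f)\text{ for some }\f\in\cHNA_{k,\ell}\right\}
$$
is constructible.
\end{lem}
\begin{proof}
After adding a constant to $\f$, we may write $\f=k^{-1}\f_\fa$. Take $a=\g/k$ and $b=1+\g E(\f)$. The non-log canonical locus of $\fa^a\tau^b$ is the union of the centers of all divisors with negative log discrepancy. It is enough to use the divisors on a log resolution, whatever the sign of $b$. By~\eqref{equ:discr}, this locus equals $Z_\g(\f)\times\{0\}$, which is thus closed. The trivial valuation does not contribute, because $\sup\f\ge E(\f)$.

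For the second assertion we may assume that $kL$ is globally generated, since otherwise $\cHNA_{k,\ell}$ is empty. The ideals in question are then generated by the chains of subspaces $W_0\subset\dots\subset W_{k\ell}=H^0(X,kL)$, so they are parametrized by a finite union of flag varieties. By generic smoothness and Noetherian induction, this parameter space is covered by the images of finitely many varieties, over each of which there is a simultaneous log resolution whose divisors have irreducible fibers.

On each of these varieties, the log discrepancies of the divisors and the orders of $\fa$ and $\tau$ along them are constant. So is the intersection number $E(\f)$. The sets $Z_\g(\f)$ thus form a constructible family, and we conclude by Chevalley's theorem.
\end{proof}

For rational $\g$, the set $Z_\g(\f)$ is nonempty exactly when $\g\f$ has negative Ding invariant on $(X,\g L)$. Now $(X,\g L)$ is Ding-semistable if and only if $\g\le\delta(X,L)$~\cite[Theorem 7.3]{BBJ}. It follows that
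\begin{equation}\label{equ:min}
\min\Gamma=\inf_{x\in X}\delta(\{x\})=\delta(X,L)>0.
\end{equation}

\section{A valuative criterion for the convex majorants}\label{sec:crit}
This section is devoted to the following result. It is essential for us that the matrix is allowed to vary in (ii).

\begin{thm}\label{thm:crit}
Let $0<\g<\bar\g$.
\begin{itemize}
\item[(i)] If $\nu$ is a probability measure with $\delta(\supp\nu)<\g$, then $F_\g(B(\nu))=-\infty$.
\item[(ii)] Let $\g_j\to\g$, let $B_j\to B$ in $\cC$, and let $u_j\in\cE^1_{\sup}$ satisfy
$$
T_j:=-E(u_j)\to+\infty\quad\text{and}\quad\limsup_jT_j^{-1}G_{\g_j}(B_j,u_j)\le0.
$$
Then $\delta(Z_B)\le\g$. More precisely, for each $\g'>\g$ there is $\f\in\cHNA_{k,\ell}$ with $Z_B\subset Z_{\g'}(\f)$, where $k$ and $\ell$ depend only on $(X,L,\g,\g')$.
\end{itemize}
\end{thm}

\subsection{From test configurations to Bergman kernels}
We first prove (i). Pick $\f$ as in~\eqref{equ:FS} with $\supp\nu\subset Z_\g(\f)$, and let $U$ be the ray in Theorem~\ref{thm:BBJ}~(i).

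\begin{lem}\label{lem:decay}
If $v\in\Xdiv$ is nontrivial and $x\in c(v)$, then $K_{U_t}(x)\le Ce^{2(A(v)+\g\f(v))t}$ for some constant $C$ and all $t>0$.
\end{lem}
\begin{proof}
Write $v=c\ord_F$, where $F$ is a prime divisor on a smooth model $\pi\colon Y\to X$, and set $a=A(\ord_F)$. Near a general point of $F$, choose a relatively compact unit polydisc with coordinates $(z_1,z')$, such that $F=\{z_1=0\}$ and $\pi^*\mu$ is comparable to $|z_1|^{2a-2}$ times Lebesgue measure.

On this polydisc $|\pi^*\sigma_j|\le C|z_1|^{\ord_F\sigma_j}$. Hence $\pi^*U_t\le t\f(v)+C$ on the region $\{|z_1|<e^{-ct}\}$. Integrating over this region and applying the submean inequality in $z_1$, we get
$$
\int_X|s|^2e^{-2\g U_t}\mu\ge C^{-1}e^{-2(\g\f(v)+ca)t}\int_{\{z_1=0\}}|\pi^*s|^2
$$
for all $s\in H^0(X,M)$. The last integral is a semipositive Hermitian form on a finite-dimensional space. It vanishes only on sections that vanish on $\pi(F)$, and hence at $x$. It is therefore at least $C^{-1}|s(x)|^2$. As $ca=A(v)$, the lemma follows.
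\end{proof}

Let $x_1,\dots,x_r\in\supp\nu$ be as in~\eqref{equ:kernel}, for $B=B(\nu)$. Each $x_i$ lies in the center of a valuation $v_i$ with $\g^{-1}A(v_i)+\f(v_i)<E(\f)$. By~\eqref{equ:kernel} and Lemma~\ref{lem:decay},
$$
G_\g(B,U_t)\le t\max_i\left\{\g^{-1}A(v_i)+\f(v_i)-E(\f)\right\}+O(1).
$$
This tends to $-\infty$, which proves (i).

\subsection{From non-coercive sequences to test configurations}\label{sec:ray}
We now assume the hypotheses of (ii).

\begin{lem}\label{lem:ray}
There is a psh ray $U$ in $\cE^1_{\sup}$ and a constant $C$ such that, for all $t>0$,
$$
E(U_t)\ge-t\quad\text{and}\quad\sup_{Z_B}K_{U_t}\le Ce^{-2\g t}.
$$
\end{lem}
\begin{proof}
Set $U^j_t=[0,u_j]_{t/T_j}$ for $0\le t\le T_j$. Then $\sup U^j_t=0$ and $E(U^j_t)=-t$. The numbers $G_{\g_j}(B_j,0)$ are bounded. By convexity, there is thus a constant $C$ such that, for every $t$,
\begin{equation}\label{equ:segments}
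\limsup_jG_{\g_j}(B_j,U^j_t)\le C.
\end{equation}
The functions $U^j_t$ are uniformly bounded in $L^1(X)$. After passing to a subsequence, $U^j$ therefore converges in $L^1_{\mathrm{loc}}$ to a psh ray $U$, and $U^j_t\to U_t$ weakly for almost every $t$.

For these $t$ we have $\sup U_t=0$ and $E(U_t)\ge-t$. By Lemma~\ref{lem:skoda}, the matrix $H_{U^j_t}$ for the parameter $\g_j$ converges to the matrix $H_{U_t}$ for the parameter $\g$. Since $E(U^j_t)=-t$, the bound~\eqref{equ:segments} gives
$$
\tr\left(BH_{U_t}^{-1}B\right)\le e^{2\g(C-t)}.
$$
These three properties extend to all $t>0$, because $t\mapsto U_t$ is continuous in $\cE^1$. We conclude by~\eqref{equ:kernel}.
\end{proof}

The next step turns the decay of the Bergman kernel into a local statement.

\begin{lem}\label{lem:nonint}
For $x\in Z_B$ and $0<\la<1$, the function $e^{-2\g U}|\tau|^{2\g\la-2}$ is not integrable on any neighborhood of $(x,0)$ in $X\times\C$.
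\end{lem}
\begin{proof}
By Kiselman's minimum principle~\cite{Kis}, the function $\psi:=\inf_{t>0}(U_t+\la t)$ is $\om$-psh or identically $-\infty$. We claim that $e^{-2\g\psi}$ is not integrable near $x$. Otherwise, Lemma~\ref{lem:gg} gives a section $s$ with $s(x)\ne0$ and
$$
\int_X|s|^2e^{-2\g U_t}\mu\le e^{2\g\la t}\int_X|s|^2e^{-2\g\psi}\mu=O(e^{2\g\la t}).
$$
Then $K_{U_t}(x)\ge C^{-1}e^{-2\g\la t}$, which contradicts Lemma~\ref{lem:ray}.

The function $t\mapsto U_t$ is pointwise convex and bounded above, hence nonincreasing. Given $T,t_0>0$, we thus have $U_t+\la t\le U_{t_0}+\la t_0+T+1$ for $t\in[t_0+T,t_0+T+1]$. Optimizing over $t_0$ yields
$$
\int_T^\infty e^{-2\g(U_t+\la t)}dt\ge e^{-2\g(T+1)}e^{-2\g\psi}
$$
on $X$. We integrate this over a neighborhood of $x$ and substitute $t=-\log|\tau|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}~(ii)]
Pick $\g''\in(\g,\g')$ and set $\e=1/\g''-1/\g'$. With $\alpha$ as in~\eqref{equ:alpha} and $m_0$ as in Theorem~\ref{thm:BBJ}, choose $\la\in(0,1)$ and positive integers $m>\g$ and $\ell$ such that, for $k=m+m_0$,
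\begin{equation}\label{equ:choices}
\frac{\g k}{m-\g}\le\g'',\qquad\la':=\frac{m\la-1}{k}>\frac1{1+\alpha\e},\qquad\ell\left(1-\frac{\g''}{\g'}\right)>1.
\end{equation}
These choices depend only on $(X,L,\g,\g')$. Let $\fa_m$ and $\f_m$ be attached to $U$ as in Theorem~\ref{thm:BBJ}~(ii), and set
$$
\f:=\max\{\f_m,-\ell\}.
$$
This function corresponds to the ideal $\fa_m+(\tau^{k\ell})$, so it lies in $\cHNA_{k,\ell}$. Further, $E(\f)\ge E(\f_m)\ge-1$. Given $x\in Z_B$, it is thus enough to find a valuation whose center contains $x$, and at which $A/\g'+\f<-1$.

Write $|\fa_m|^2$ for the sum of the squared moduli of generators of $\fa_m$ near $(x,0)$. By definition, $|\fa_m|^2e^{-2mU}$ is integrable near this point. We have
$$
e^{-2\g U}|\tau|^{2\g\la-2}=\left(|\fa_m|^2e^{-2mU}\right)^{\g/m}\cdot|\fa_m|^{-2\g/m}|\tau|^{2\g\la-2}.
$$
By Lemma~\ref{lem:nonint} and H\"older's inequality with exponents $m/\g$ and $m/(m-\g)$, the function $|\fa_m|^{-2a}|\tau|^{-2b}$ is not integrable near $(x,0)$, where
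$$
a=\frac{\g}{m-\g},\qquad b=\frac{m(1-\g\la)}{m-\g}=1-a(m\la-1).
$$
On an equivariant log resolution, some component of the central fiber whose image contains $(x,0)$ must then have nonpositive log discrepancy with respect to $\fa_m^a\tau^b$. By~\eqref{equ:discr}, we obtain $v\in\Xdiv$ with $x\in c(v)$ and $A(v)+ak\f_m(v)\le-a(m\la-1)$. Dividing by $ak$, and using $ak\le\g''$, we get
\begin{equation}\label{equ:val}
A(v)/\g''+\f_m(v)\le-\la'.
\end{equation}

Suppose first that $\f_m(v)\ge-\ell$. By~\eqref{equ:val} and~\eqref{equ:alpha} we have $A(v)\ge\alpha\la'$, so that
$$
A(v)/\g'+\f(v)\le-\la'-\e A(v)\le-\la'(1+\alpha\e)<-1.
$$

Suppose next that $\f_m(v)<-\ell$, and set $r=\ell/|\f_m(v)|\in\Q\cap(0,1)$. The function $s\mapsto\f_m(sv)$ is convex and vanishes at $0$. Hence $\f_m(rv)\le-\ell$, that is, $\f(rv)=-\ell$. By~\eqref{equ:val} we also have $A(rv)\le\g''\ell$. Therefore
$$
A(rv)/\g'+\f(rv)\le-\ell\left(1-\g''/\g'\right)<-1.
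$$
Since $rv$ and $v$ have the same center, the proof is complete.
\end{proof}

\section{Thresholds and blow-up}\label{sec:blow}
We now deduce the structure of $\Gamma$ and $\Sigma_\g$, and prove Theorem B. The following observation is used repeatedly. Since $G_\g\ge D_\g$, Lemma~\ref{lem:skoda} shows that $G_\g$ is bounded below on $\cC\times\cE^1_C$, locally uniformly in $\g$. Thus if $\g_j\to\g$ and $u_j\in\cE^1_{\sup}$ satisfy $G_{\g_j}(B_j,u_j)\to-\infty$, the hypothesis on $u_j$ in Theorem~\ref{thm:crit}~(ii) holds.

\subsection{The structure of the thresholds}
\begin{lem}\label{lem:helly}
Let $\nu$ be a probability measure, and $B=B(\nu)$. Then $F_\g(B)$ is $-\infty$ for $\g>\delta(\supp\nu)$, and finite for $\g<\delta(Z_B)$. If $\delta(\supp\nu)<\bar\g$, then
$$
\delta(\supp\nu)=\delta(Z_B)=\delta(Z)
$$
for some nonempty set $Z\subset\supp\nu$ with at most $N^2$ points.
\end{lem}
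\begin{proof}
The first two assertions are the two parts of Theorem~\ref{thm:crit}. As $\supp\nu\subset Z_B$, they imply the first equality. For the second, apply the first to a measure with the same moment matrix, supported on at most $N^2$ points of $\supp\nu$.
\end{proof}

In particular,
$$
\Sigma_\g=\{B\in\cC\mid\delta(Z_B)\le\g\}=\{B(\nu)\mid\delta(\supp\nu)\le\g\}.
$$

\begin{prop}\label{prop:struct}
The set $\Sigma_\g$ is compact and semialgebraic, and $\Gamma$ is well-ordered.
\end{prop}
\begin{proof}
Set $q=N^2$ and
$$
Y_\g:=\left\{x\in X^q\mid\delta(\{x_1,\dots,x_q\})\le\g\right\}.
$$
Let $x^j\in Y_\g$ converge to $x$ in the Euclidean topology. Let $B_j$ and $B$ be the moment matrices of the corresponding empirical measures. For $\g_j=\g+1/j$ we have $F_{\g_j}(B_j)=-\infty$, so Theorem~\ref{thm:crit}~(ii) applies and shows that $x\in Y_\g$. Thus $Y_\g$ is closed in the Euclidean topology.

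Fix $\g'\in(\g,\bar\g)$. The same argument for a constant sequence shows that $Y_\g$ is contained in the constructible set $Q$ of Lemma~\ref{lem:constr}, for the parameter $\g'$ and suitable $k,\ell$. By definition, $Q\subset Y_{\g'}$. The Zariski and Euclidean closures of $Q$ agree, so that $Y_\g\subset\overline Q\subset Y_{\g'}$. Since $Y_\g=\bigcap_{\g'>\g}Y_{\g'}$, it follows that $Y_\g$ is Zariski closed.

The set $\Sigma_\g$ is the image of the product of $Y_\g$ and a simplex under the real algebraic map $(x,t)\mapsto\sum_it_i\iota(x_i)$. It is therefore compact and semialgebraic.

By Noetherianity, $Y_{\g'}=Y_\g$ for some $\g'>\g$. By Lemma~\ref{lem:helly}, no finite set has its threshold in $(\g,\g')$, so this interval does not meet $\Gamma$. As $\g$ and $\bar\g$ are arbitrary and $\min\Gamma>0$, the set $\Gamma$ contains no strictly decreasing sequence.
\end{proof}

The next result extends the improved Moser--Trudinger inequality of Chen and Li~\cite{ChLi}. For $B=B_u$, it bounds $D_\g(u)$ from below when the measure $\mu_{\g,u}$ stays away from the sets of threshold at most $\g$.

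\begin{prop}\label{prop:coer}
For each compact set $P\subset\cC\setminus\Sigma_\g$, there are $\e,C>0$ such that
$$
G_\g(B,u)\ge-\e E(u)-C\quad\text{for all }B\in P\text{ and }u\in\cE^1_{\sup}.
$$
\end{prop}
\begin{proof}
Otherwise there are $B_j\to B$ in $P$ and $u_j\in\cE^1_{\sup}$ with $G_\g(B_j,u_j)<-E(u_j)/j-j$. This forces $E(u_j)\to-\infty$. Theorem~\ref{thm:crit}~(ii) then gives $B\in\Sigma_\g$, a contradiction.
\end{proof}

\subsection{Proof of Theorem B}
Take $\bar\g>\g$, and set $B_j=B(\MA(u_j))$, so that $B_j\to B:=B(\nu)$. If $E(u_j)$ were bounded along a subsequence, then $u_j$ would be uniformly bounded along it, by Lemma~\ref{lem:skoda} and Theorem~\ref{thm:CY}. Hence $E(u_j)\to-\infty$. By Proposition~\ref{prop:G}~(i) and~(iv), every $w\in\cE^1$ satisfies
\begin{equation}\label{equ:minimizer}
D_{\g_j}(u_j)=G_{\g_j}(B_j,u_j)\le G_{\g_j}(B_j,w).
\end{equation}
Taking $w=0$, we see that $G_{\g_j}(B_j,u_j)$ is bounded above. By Theorem~\ref{thm:crit}~(ii), $\delta(\supp\nu)\le\delta(Z_B)\le\g$.

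If $D_{\g_j}(u_j)\ge-C$, letting $j\to\infty$ in~\eqref{equ:minimizer} gives $F_\g(B)\ge-C$. By Theorem~\ref{thm:crit}~(i), we then have $\delta(\supp\nu)\ge\g$. Finally, Lemma~\ref{lem:helly} shows that $\g=\delta(\supp\nu)$ is the threshold of a nonempty finite set, and so belongs to $\Gamma$.\qed

\section{Low sublevel sets}\label{sec:top}
In this section we prove Theorem A and Corollary C. We assume throughout that $\g\notin\Gamma$.

\subsection{Proof of Theorem A}
The assertions on $\Gamma$ are~\eqref{equ:min} and Proposition~\ref{prop:struct}.

Each $B\in\Sigma_\g$ is the moment matrix of a measure whose support is a finite set of threshold at most $\g$. Since $\g\notin\Gamma$, this threshold is less than $\g$, and $F_\g(B)=-\infty$. Hence every $O_a$ is an open neighborhood of $\Sigma_\g$. By Proposition~\ref{prop:coer}, $F_\g$ is bounded below outside any open neighborhood of $\Sigma_\g$, so the $O_a$ form a basis of neighborhoods.

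A compact semialgebraic set is triangulable~\cite{BCR}, hence a neighborhood retract. There is thus a retraction $r\colon O_{a_0}\to\Sigma_\g$ for some $a_0$. For each $a$, we can further find $a'\le\min\{a,a_0\}$ such that
\begin{equation}\label{equ:retract}
\text{the segment }[B,r(B)]\text{ lies in }O_a\text{ for all }B\in O_{a'}.
\end{equation}
This says that the inclusion of $\Sigma_\g$ in the inverse system $(O_a)_a$ is an isomorphism in the pro-homotopy category. The equivalences of Theorem~\ref{thm:red} commute with inclusions, so $\Sigma_\g$ is also isomorphic to the system $(\{D_\g<a\})_a$. This proves (ii).

The latter system does not involve $M$. A change of $\mu$ modifies $D_\g$ by a bounded function, and so does a change of $\om$, after translating potentials. Since the homotopy category embeds fully faithfully in its pro-category, the homotopy type of $\Sigma_\g$ is independent of all these choices. This completes the proof of (i).

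By Theorem~\ref{thm:red}, part (iii) follows from the next result, in which $O_{+\infty}=\cC$.

\begin{thm}\label{thm:deform}
Let $a\in\R\cup\{+\infty\}$. If~\eqref{equ:MA} has no solution with $D_\g(u)<a$, then the inclusion $\Sigma_\g\subset O_a$ is a homotopy equivalence.
\end{thm}
\begin{proof}
We first show that for each real $c<a$ there is $\kappa>0$, with $c+\kappa/2<a$, such that $O_{c+\kappa/2}$ can be deformed within itself into $O_{c-\kappa/2}$, keeping $\Sigma_\g$ fixed.

Pick $b\in(c,a)$ and a compact neighborhood $\Omega\subset O_{c-1}$ of $\Sigma_\g$ in $\cC$. By Proposition~\ref{prop:coer}, there is $C$ such that any $u\in\cE^1_{\sup}$ with $G_\g(B,u)<b$ for some $B\notin\Omega$ lies in $\cE^1_C$. Let $\kappa$ be given by Lemma~\ref{lem:ricci}~(ii) for $C$ and $b$. We may assume that $\kappa<\min\{1,b-c\}$.

On $O=O_{c+\kappa/2}$, let $g$ be the function equal to $c-1$ on $\Omega$ and to $c+\kappa/2$ elsewhere. It is lsc and $F_\g<g$, so Lemma~\ref{lem:select} provides a map $\Phi$. For $B\in O$ and $u=\Phi(B)$, set
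$$
h_s(B):=\begin{cases}(1-s)B+sB_u&\text{if }0\le s\le1,\\ B_{(2-s)u+(s-1)R(u)}&\text{if }1\le s\le2.\end{cases}
$$
This is continuous in $(s,B)$, by Lemma~\ref{lem:skoda}. Proposition~\ref{prop:G}~(i),~(ii) and Lemma~\ref{lem:ricci}~(i) give
$$
F_\g(h_s(B))\le G_\g(B,u)<g(B)\quad\text{for all }s\in[0,2].
$$
If $B\notin\Omega$, then $u\in\cE^1_C$, and hence
$$
F_\g(h_2(B))\le D_\g(R(u))\le D_\g(u)-\kappa<c-\kappa/2.
$$
Choose a continuous function $\chi\colon\cC\to[0,1]$ equal to $0$ on $\Sigma_\g$ and to $1$ outside $\Omega$. Then $(s,B)\mapsto h_{s\chi(B)}(B)$ is the required deformation.

Now let $P\subset O_a$ be a compact set containing $\Sigma_\g$. Let $c$ be the infimum of the $c'<a$ such that $P$ can be deformed within $O_a$ into $O_{c'}$, keeping $\Sigma_\g$ fixed. Such $c'$ exist because $P$ is compact, and the first step shows that $c=-\infty$. By~\eqref{equ:retract}, $P$ can then be deformed into $\Sigma_\g$ in the same way.

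It follows that the inclusion $\Sigma_\g\subset O_a$ is a weak homotopy equivalence; if $\Sigma_\g$ is empty, so is $O_a$. Both spaces are absolute neighborhood retracts, and we conclude by Whitehead's theorem.
\end{proof}

\subsection{Proof of Corollary C}
If~\eqref{equ:MA} has no solution, Theorem~\ref{thm:deform} shows that $\Sigma_\g$ is homotopy equivalent to the convex set $\cC$. This proves the first assertion. The second one follows from a general criterion.

\begin{prop}\label{prop:aut}
Let $f$ be an automorphism of $X$ preserving $c_1(L)$. If $\Sigma_\g$ is contractible, then there is a nonempty $f$-invariant Zariski closed set $Z$ with $\delta(Z)\le\g$.
\end{prop}
\begin{proof}
The functions $F_\g$ depend on $L$ only through $\om$. By Lemma~\ref{lem:helly}, thresholds therefore depend only on the numerical class of $L$, and are preserved by $f$.

Take for $M_0$ a multiple of $L$, and fix an admissible $M'=p'M_0$. Then choose an admissible $M=pM_0$ such that $M-\Delta$ is globally generated for every divisor $\Delta$ numerically equivalent to $M'$. This is possible by Kodaira vanishing and Castelnuovo--Mumford regularity. We define $\Sigma_\g$ by means of $M$.

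The correspondence $B\mapsto\{B(f_*\nu)\mid B(\nu)=B\}$ sends $\Sigma_\g$ to itself. It has closed graph, and nonempty compact convex values. As $\Sigma_\g$ is a contractible compact polyhedron, the Eilenberg--Montgomery theorem~\cite{EM} gives a fixed point. We thus obtain $\nu$ with $B(f_*\nu)=B(\nu)\in\Sigma_\g$. Its support $S$ satisfies $\delta(S)\le\g$, and $S$ and $f(S)$ lie on the same members of $|M|$.

Let $\Delta$ be an effective divisor numerically equivalent to $M'$. Since $|M-\Delta|$ is base point free, $\Delta$ contains $S$ if and only if it contains $f(S)$. The intersection $Z$ of all such $\Delta$ containing $S$ is therefore $f$-invariant. It lies in the common zero set of the sections of $M'$ that vanish on $S$. By Lemma~\ref{lem:helly}, applied to $M'$, we get $\delta(Z)\le\g$.
\end{proof}

On an abelian variety, take for $f$ a translation with dense orbits. The only nonempty invariant closed set is $X$, and $\delta(X)=+\infty$ by Lemma~\ref{lem:constr}. Hence $\Sigma_\g$ is not contractible, and Corollary C is proved.

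\subsection{Examples}
\begin{exam}\label{exam:curve}
Let $X$ be a curve, and $Z=\{x_1,\dots,x_k\}$. We claim that $\delta(Z)=2k/V$.

For rational $0<\e<V/k$, the deformation to the normal cone of $Z$ gives the function $\f(v)=-\e\min\{v(Z),1\}$ in $\cHNA$, with $E(\f)=-k\e^2/(2V)$. Testing with $\ord_{x_i}$, we find that $Z\subset Z_\g(\f)$ if $\g^{-1}<\e-k\e^2/(2V)$. Letting $\e\to V/k$ gives $\delta(Z)\le2k/V$.

Conversely, suppose that $Z\subset Z_\g(\f)$, with $E(\f)=0$. Then $\f(c_i\ord_{x_i})<-c_i/\g$ for some $c_i>0$. By~\cite{BHJ1}, $E(\f)$ is the barycenter of the limit distribution of the normalized weights of $\f$ on $H^0(X,mL)$. A section of normalized weight at least $\la$ vanishes at $x_i$ to order at least $m(\g^{-1}+\la/c_i)$. With $b=\sum_ic_i^{-1}$, the mass of $[\la,+\infty)$ is thus at most $V^{-1}\max\{V-k/\g-b\la,0\}$. Comparison with a uniform distribution gives $0=E(\f)\le b^{-1}(V/2-k/\g)$, that is, $\g\ge2k/V$.

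It follows that $\Gamma=\frac2V\Z_{>0}$. For $2k/V<\g<2(k+1)/V$ and $M$ of large degree, $\nu\mapsto B(\nu)$ identifies the measures supported on at most $k$ points with $\Sigma_\g$. This space is not contractible~\cite{Dja,KK}, so Corollary C contains Djadli's theorem for orientable surfaces.
\end{exam}

\begin{exam}
The topological hypothesis in Corollary C cannot be dropped. Let $X$ be a Fano manifold, $L=-K_X$, and suppose that $\delta(X,L)<\g<1$. By~\cite[Theorem C]{BBJ}, the equation $\Ric(\om_u)=\g\om_u+\theta$ has no solution when $\theta>0$. For every such $\g$ outside $\Gamma$, the set $\Sigma_\g$ and all the sublevel sets of $D_\g$ for such a $\theta$ are therefore contractible.
\end{exam}

\begin{thebibliography}{BBEGZ}

\bibitem[Aub]{Aub} T.~Aubin. \emph{R\'eduction du cas positif de l'\'equation de Monge--Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes \`a la d\'emonstration d'une in\'egalit\'e}. J. Funct. Anal. \textbf{57} (1984), 143--153.

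\bibitem[Berm]{Berm} R.~J. Berman. \emph{A thermodynamical formalism for Monge--Amp\`ere equations, Moser--Trudinger inequalities and K\"ahler--Einstein metrics}. Adv. Math. \textbf{248} (2013), 1254--1297.

\bibitem[BBEGZ]{BBEGZ} R.~J. Berman, S.~Boucksom, P.~Eyssidieux, V.~Guedj and A.~Zeriahi. \emph{K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties}. J. Reine Angew. Math. \textbf{751} (2019), 27--89.

\bibitem[BBGZ]{BBGZ} R.~J. Berman, S.~Boucksom, V.~Guedj and A.~Zeriahi. \emph{A variational approach to complex Monge--Amp\`ere equations}. Publ. Math. IH\'ES \textbf{117} (2013), 179--245.

\bibitem[BBJ]{BBJ} R.~J. Berman, S.~Boucksom and M.~Jonsson. \emph{A variational approach to the Yau--Tian--Donaldson conjecture}. J. Amer. Math. Soc. \textbf{34} (2021), 605--652.

\bibitem[BDL]{BDL} R.~J. Berman, T.~Darvas and C.~H. Lu. \emph{Convexity of the extended K-energy and the large time behavior of the weak Calabi flow}. Geom. Topol. \textbf{21} (2017), 2945--2988.

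\bibitem[Bern]{Bern} B.~Berndtsson. \emph{Curvature of vector bundles associated to holomorphic fibrations}. Ann. of Math. \textbf{169} (2009), 531--560.

\bibitem[BK]{BK} Z.~B\l ocki and S.~Ko\l odziej. \emph{On regularization of plurisubharmonic functions on manifolds}. Proc. Amer. Math. Soc. \textbf{135} (2007), 2089--2093.

\bibitem[BlJ]{BlJ} H.~Blum and M.~Jonsson. \emph{Thresholds, valuations, and K-stability}. Adv. Math. \textbf{365} (2020), 107062.

\bibitem[BCR]{BCR} J.~Bochnak, M.~Coste and M.-F. Roy. \emph{Real algebraic geometry}. Springer, 1998.

\bibitem[BHJ1]{BHJ1} S.~Boucksom, T.~Hisamoto and M.~Jonsson. \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}. Ann. Inst. Fourier \textbf{67} (2017), 743--841.

\bibitem[BHJ2]{BHJ2} S.~Boucksom, T.~Hisamoto and M.~Jonsson. \emph{Uniform K-stability and asymptotics of energy functionals in K\"ahler geometry}. J. Eur. Math. Soc. \textbf{21} (2019), 2905--2944.

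\bibitem[BM]{BM} H.~Brezis and F.~Merle. \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}. Comm. Partial Differential Equations \textbf{16} (1991), 1223--1253.

\bibitem[CL]{CL} C.-C. Chen and C.-S. Lin. \emph{Topological degree for a mean field equation on Riemann surfaces}. Comm. Pure Appl. Math. \textbf{56} (2003), 1667--1727.

\bibitem[ChLi]{ChLi} W.~Chen and C.~Li. \emph{Prescribing Gaussian curvatures on surfaces with conical singularities}. J. Geom. Anal. \textbf{1} (1991), 359--372.

\bibitem[Dar]{Dar} T.~Darvas. \emph{The Mabuchi geometry of finite energy classes}. Adv. Math. \textbf{285} (2015), 182--219.

\bibitem[DZ]{DZ} T.~Darvas and K.~Zhang. \emph{Twisted K\"ahler--Einstein metrics in big classes}. Comm. Pure Appl. Math. \textbf{77} (2024), 4289--4327.

\bibitem[DK]{DK} J.-P. Demailly and J.~Koll\'ar. \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}. Ann. Sci. \'Ecole Norm. Sup. \textbf{34} (2001), 525--556.

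\bibitem[DJLW]{DJLW} W.~Ding, J.~Jost, J.~Li and G.~Wang. \emph{Existence results for mean field equations}. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{16} (1999), 653--666.

\bibitem[Dja]{Dja} Z.~Djadli. \emph{Existence result for the mean field problem on Riemann surfaces of all genuses}. Commun. Contemp. Math. \textbf{10} (2008), 205--220.

\bibitem[DM]{DM} Z.~Djadli and A.~Malchiodi. \emph{Existence of conformal metrics with constant $Q$-curvature}. Ann. of Math. \textbf{168} (2008), 813--858.

\bibitem[Don]{Don} S.~K. Donaldson. \emph{Some numerical results in complex differential geometry}. Pure Appl. Math. Q. \textbf{5} (2009), 571--618.

\bibitem[Dow]{Dow} C.~H. Dowker. \emph{Homology groups of relations}. Ann. of Math. \textbf{56} (1952), 84--95.

\bibitem[EM]{EM} S.~Eilenberg and D.~Montgomery. \emph{Fixed point theorems for multi-valued transformations}. Amer. J. Math. \textbf{68} (1946), 214--222.

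\bibitem[FO]{FO} K.~Fujita and Y.~Odaka. \emph{On the K-stability of Fano varieties and anticanonical divisors}. Tohoku Math. J. \textbf{70} (2018), 511--521.

\bibitem[KK]{KK} S.~Kallel and R.~Karoui. \emph{Symmetric joins and weighted barycenters}. Adv. Nonlinear Stud. \textbf{11} (2011), 117--143.

\bibitem[Kis]{Kis} C.~O. Kiselman. \emph{The partial Legendre transformation for plurisubharmonic functions}. Invent. Math. \textbf{49} (1978), 137--148.

\bibitem[Kol98]{Kol98} S.~Ko\l odziej. \emph{The complex Monge--Amp\`ere equation}. Acta Math. \textbf{180} (1998), 69--117.

\bibitem[Kol03]{Kol03} S.~Ko\l odziej. \emph{The Monge--Amp\`ere equation on compact K\"ahler manifolds}. Indiana Univ. Math. J. \textbf{52} (2003), 667--686.

\bibitem[LS]{LS} Y.~Y. Li and I.~Shafrir. \emph{Blow-up analysis for solutions of $-\Delta u=Ve^u$ in dimension two}. Indiana Univ. Math. J. \textbf{43} (1994), 1255--1270.

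\bibitem[Mal]{Mal} A.~Malchiodi. \emph{Morse theory and a scalar field equation on compact surfaces}. Adv. Differential Equations \textbf{13} (2008), 1109--1129.

\bibitem[RWN]{RWN} J.~Ross and D.~Witt Nystr\"om. \emph{Analytic test configurations and geodesic rays}. J. Symplectic Geom. \textbf{12} (2014), 125--169.

\bibitem[Rub]{Rub} Y.~A. Rubinstein. \emph{Some discretizations of geometric evolution equations and the Ricci iteration on the space of K\"ahler metrics}. Adv. Math. \textbf{218} (2008), 1526--1565.

\bibitem[StT]{StT} M.~Struwe and G.~Tarantello. \emph{On multivortex solutions in Chern--Simons gauge theory}. Boll. Unione Mat. Ital. Sez. B (8) \textbf{1} (1998), 109--121.

\bibitem[SzT]{SzT} G.~Sz\'ekelyhidi and V.~Tosatti. \emph{Regularity of weak solutions of a complex Monge--Amp\`ere equation}. Anal. PDE \textbf{4} (2011), 369--378.

\bibitem[Zer]{Zer} A.~Zeriahi. \emph{Volume and capacity of sublevel sets of a Lelong class of plurisubharmonic functions}. Indiana Univ. Math. J. \textbf{50} (2001), 671--703.

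\bibitem[Zha]{Zha} K.~Zhang. \emph{A quantization proof of the uniform Yau--Tian--Donaldson conjecture}. J. Eur. Math. Soc. \textbf{26} (2024), 4763--4778.

\end{thebibliography}

\end{document}
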